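# Local triviality of the Albanese map without nefness, in Fujiki's class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao proved that the Albanese map of a projective manifold with nef anticanonical bundle is locally trivial. We prove this for normal varieties in Fujiki's class $\mathcal C$, and we replace nefness by pseudo-effectivity together with a sharp integrability condition along one fibre. For manifolds it suffices that the minimal multiplicities of $-K_X$ along one fibre be bounded by a constant less than $1$. The constant $1$ is optimal.

## 1. Introduction

Varieties are compact, reduced and irreducible. A variety is in class $\mathcal C$ if it is bimeromorphic to a compact Kähler manifold. A map $(X,\Delta)\to S$ is *locally constant* if it is the fibre bundle associated with a representation $\pi_1(S)\to\operatorname{Aut}(F,\Delta_F)$. Such a map is locally trivial.

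A *weight* $\psi$ on a line bundle is a singular metric $e^{-\psi}$ with $\psi$ locally quasi-plurisubharmonic. The canonical section $s_B$ of an effective divisor $B$ satisfies $dd^c\log|s_B|^2=[B]$. MRC stands for maximal rationally connected.

### Previous results

* Cao [Cao19] proved local triviality of the Albanese map for projective manifolds with $-K_X$ nef. This was extended to the MRC fibration and to projective klt pairs in [CH, CCM, MW].
* The strongest result so far is due to Matsumura, Wang, Wu and Zhang [MWWZ]. A *Kähler* generalized klt pair with $K_X+\Delta+\boldsymbol\beta_X\equiv0$ and $\boldsymbol\beta$ *nef* has, after a quasi-étale cover, a locally constant MRC fibration over a Calabi–Yau variety. This covers all compact Kähler manifolds with $-K_X$ nef.
* In class $\mathcal C$, local triviality of the Albanese map was known for manifolds with $c_1=0$ [BCDG]. For log canonical pairs with $-(K_X+\Delta)$ nef, the map was known to be surjective with connected fibres [FGSW].
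* For non-nef $-K_X$, local triviality was known for Kähler manifolds with a *semipositive* weight on $-K_X$ whose multiplier ideal is trivial everywhere [DPS01, §2.7]. This hypothesis does not cover the nef case. It was also known for projective manifolds whose non-nef locus does not dominate the base [EIM].

### New results

Let $X$ be a compact manifold with a Hermitian form $\omega$ and with $-K_X$ pseudo-effective. Boucksom's *minimal multiplicity* [Bou] is
$$\nu(-K_X,x)=\sup_{\varepsilon>0}\ \inf\{\nu(T,x): T\in c_1(X),\ T\ge-\varepsilon\omega\},$$
where $\nu(T,x)$ is the Lelong number. The bundle $-K_X$ is nef exactly when all these numbers vanish.

**Theorem 1.** *Let $X$ be a manifold in class $\mathcal C$ with $-K_X$ pseudo-effective. Suppose that*
$$\sup_{x\in F}\nu(-K_X,x)<1$$
*for one nonempty fibre $F$ of the Albanese map. Then the Albanese map is surjective and locally constant.*

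This is a special case of a theorem on singular pairs. Let $X$ be a normal variety in class $\mathcal C$, and let $\Delta\ge0$ be a Weil $\mathbb R$-divisor. No Cartier assumption is made.

**Condition (K).** There exist a resolution $\mu:W\to X$ with a Kähler form $\omega$, an effective $\mu$-exceptional integral divisor $E$, weights $\psi_i$ on $E-K_W$, and numbers $\varepsilon_i,\delta_i\in(0,1]$ such that:

1. $\varepsilon_i/\delta_i\to0$;
2. $dd^c\psi_i\ge[\Delta_W]-\varepsilon_i\omega$, where $\Delta_W$ is the strict transform of $\Delta$;
3. for each $i$, the analytic set where $|s_E|^2e^{-(1+\delta_i)\psi_i}$ is not locally integrable misses the general fibre of the MRC fibration of $W$.

Item 3 holds as soon as this set misses one nonempty fibre of the Albanese map of $W$. Indeed, the Albanese map contracts the MRC fibres, so an analytic set that dominates the MRC base has the same Albanese image as $W$.

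**Theorem 2.** *Suppose that $(X,\Delta)$ satisfies (K). Let $f:X\to A=\mathbb C^q/\Lambda$ be a holomorphic map whose image lies in no translate of a proper subtorus, for example the Albanese morphism. Then the translation action of $\mathbb C^q$ on $A$ lifts to a holomorphic action on $X$ that preserves every component of $\Delta$. Hence $f$ is surjective and locally constant, and*
$$(X,\Delta)\times_A\mathbb C^q\simeq\mathbb C^q\times(F,\Delta_F).$$

**Theorem 3.** *Suppose that $(X,\Delta)$ satisfies (K) and that $X$ is smooth. Then the MRC fibration is represented by a holomorphic locally constant map $(X,\Delta)\to S$ onto a manifold in class $\mathcal C$ with $c_1(S)=0$ in $H^2(S,\mathbb R)$. If $X$ is Kähler, its universal cover is a product of some $\mathbb C^m$, simply connected Calabi–Yau and hyperkähler manifolds, and a rationally connected manifold.*

**Theorem 2 implies Theorem 1.** Let $c<1$ be the supremum in Theorem 1, and fix $\delta\in(0,1]$ with $(1+\delta)c<1$. Let $\psi_i$ have minimal singularities among the weights on $-K_X$ with curvature $\ge-\omega/i$. Its Lelong numbers on $F$ are at most $c$. By Skoda's theorem, $e^{-(1+\delta)\psi_i}$ is integrable near $F$. Pulling back to a Kähler model $W$, with $E=K_{W/X}$, gives (K).

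**The pairs of [MWWZ] satisfy (K).** On a Kähler log resolution write $K_W+B+\beta\equiv0$, where $\beta$ is nef and $B$ has coefficients less than $1$. Put $E=-\lfloor B\rfloor$. Take $\psi_i$ with curvature $[B+E]+\beta_i$, where $\beta_i\in\beta$ is smooth and $\beta_i\ge-\omega/i$. Any small constant $\delta_i=\delta$ works.

Thus Theorem 2 contains the Albanese statement for these pairs, and it removes both the Kähler hypothesis on $X$ and the nefness. Theorem 3 does the same for the structure theorem for manifolds. We do not claim a holomorphic MRC fibration for singular $X$.

**Sharpness.** Let $A$ be an elliptic curve, and let $X$ be the blow-up of $A\times\mathbb P^1$ at a point of $A\times\{0\}$. Its Albanese map has a singular fibre. We have $-K_X=H+C$, where $H$ is the pull-back of $\mathcal O_{\mathbb P^1}(1)$ and $C$ is the strict transform of $A\times\{0\}$. Since $H\cdot C=0$ and $C^2=-1$, the minimal multiplicity is $1$ on $C$ and $0$ elsewhere. So "$<1$" cannot be replaced by "$\le1$" in Theorem 1.

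Now take smooth weights $\phi_H,\phi_C$ with $dd^c\phi_H\ge0$, and put $\psi=\phi_H+(1-\delta)\log|s_C|^2+\delta\phi_C$. Then $dd^c\psi\ge-\mathrm{const}\cdot\delta\,\omega$, and $e^{-(1+\delta)\psi}$ is locally integrable. So "$\varepsilon_i/\delta_i\to0$" cannot be replaced by "$\varepsilon_i\to0$ and $\varepsilon_i/\delta_i$ is bounded".

**Method.** We use Zhang's trick [Zha] and Viehweg's diagonal argument as in [Cao19]. We work over the MRC base as in [CH, MWWZ]. The new points are:

* a uniform estimate on exceptional divisors, which controls direct images with arbitrary poles along them;
* a choice of exponents that absorbs the singularities of the $\psi_i$;
* the construction of vector fields in codimension one only, which needs no polarization and no minimal model of $X$.

## 2. Results used

Besides standard facts on currents and resolutions, we use the following statements. Three of them, (U), (M) and (F), come from recent preprints. Section 7 shows that the Moishezon case of Theorem 1 does not depend on those three.

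**(U)** (Ou [Ou].) *A compact Kähler manifold that is not uniruled has pseudo-effective canonical bundle.* By Graber–Harris–Starr, this applies to the base of an MRC fibration.

Let $\theta$ be a smooth closed real $(1,1)$-form. A singular Hermitian metric $h$ on a torsion-free sheaf has *curvature $\ge\theta$* if $he^{u}$ is Griffiths semipositive for all local potentials $u$ of $\theta$. Such metrics pass to torsion-free quotients and extend across sets of codimension two. In rank $r$ they induce metrics of curvature $\ge r\theta$ on the determinant and $\ge m\theta$ on $\operatorname{Sym}^m$. See [PT, HPS].

**(P)** ([BP, PT, Cao17, HPS].) *Let $g:V\to Z$ be a projective surjection with connected fibres between compact Kähler manifolds. Let $\Phi$ be a weight on a line bundle $M$ with $dd^c\Phi\ge g^*\theta$, and let $k\ge1$. Let $S_z\subset H^0(V_z,kK_{V_z}+M)$ consist of the sections with $\int_{V_z}|s|^{2/k}e^{-\Phi/k}<\infty$. Assume that $S_z\ne0$ for almost every $z$.*

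*(a) The bundle $kK_{V/Z}+M$ has a weight $\beta$ with $dd^c\beta\ge g^*\theta$ such that, for almost every $z$ and every $s\in S_z$, the function $|s|^2e^{-\beta}$ is bounded on $V_z$.*

*(b) If $S_z$ is the whole space for almost every $z$, then $g_*(kK_{V/Z}+M)$ has a metric of curvature $\ge\theta$.*

Here $\beta$ is the relative $k$-Bergman weight, and the metric in (b) is the $L^2$ metric for $\frac{k-1}k\beta+\frac1k\Phi$. Both constructions are local over $Z$, so subtracting local potentials reduces the statement to the usual case $\theta=0$.

**(M)** (Hacon–Xie [HX]; see [HLX] for $\mathbb Q$-factorializations.) *Let $Z$ be a compact Kähler manifold, $(Z,B)$ a klt pair and $\gamma$ a Kähler class. Suppose that $\alpha=c_1(K_Z+B)+\gamma$ is big. Then $\alpha$ has a log terminal model $\tau:Z\dashrightarrow Y$.*

This means the following. The variety $Y$ is normal and Kähler, every reflexive sheaf of rank one on $Y$ is $\mathbb Q$-Cartier, and $\tau$ is bimeromorphic and extracts no divisor. On a common resolution $\rho:\hat Z\to Z$, $\rho':\hat Z\to Y$, we have $\rho^*\alpha=\rho'^*\alpha_Y+\{J\}$. Here $\alpha_Y$ is nef, $J\ge0$ is $\rho'$-exceptional, and the components of $\rho_*J$ are exactly the divisors contracted by $\tau$.

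**(F)** (Cao–Deng–Matsumura [CDM, Theorem 1.1].) *Let $(Y,\omega_Y)$ be a klt Kähler variety. There is a finite Galois quasi-étale cover $Y'\to Y$ on which the reflexive pull-back of every pseudo-effective reflexive sheaf with $c_1=0$ is locally free and numerically flat.*

One takes a maximally quasi-étale cover. A sheaf is pseudo-effective if each of its symmetric powers has a metric of curvature $\ge-\omega_Y$ on the part of $Y_{\rm reg}$ where the sheaf is locally free.

**(T)** ([CGGN].) *A klt Kähler variety with $c_1=0$ has a finite quasi-étale cover $T\times Y_1$, where $T$ is a torus and $Y_1$ has canonical singularities and irregularity zero.*

The following lemma is due to Simpson [Sim]. We recall a proof along the lines of [Deng].

**Lemma 2.1.** *On a compact Kähler manifold, numerically flat bundles carry canonical flat holomorphic connections. These are compatible with tensor operations and with automorphisms of the manifold. Every holomorphic map between such bundles is parallel.*

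*Proof.* By [DPS94, Theorem 1.18], such a bundle has the form $(\bigoplus U_a,\bar\partial+\eta)$. Here the $U_a$ are unitary flat, with connection $D'+\bar\partial$, and $\eta$ is a strictly upper triangular $(0,1)$-form. Call this presentation *good* if $D'\eta=0$. In that case $D'+\bar\partial+\eta$ is flat.

Good presentations exist, by induction on the number of summands. Indeed, an extension of a unitary flat bundle by a bundle with a good presentation is given by a $(0,1)$-form $b$ with $\bar\partial b_a+\sum_{c>a}\eta_{ac}\wedge b_c=0$. Suppose that $D'b_c=0$ for $c>a$. Then $D'b_a$ is $\bar\partial$-closed, so it equals $D'\bar\partial u_a$ by the $\partial\bar\partial$-lemma. Replace $b$ by $b-(\bar\partial+\eta)u_a$ and continue downwards.

A holomorphic section $s$ satisfies $\bar\partial s_a+\sum_{c>a}\eta_{ac}s_c=0$. If $D's_c=0$ for $c>a$, then $D'\bar\partial s_a=0$, so $s_a$ is harmonic and $D's_a=0$. Hence $s$ is parallel. Good presentations are stable under duals, tensor products and pull-backs. Applying the last observation to Hom bundles proves the remaining assertions, including independence of the presentation. ∎

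## 3. The model and its exceptional divisors

Assume (K). It persists on any higher Kähler model $b:W'\to W$, with the weights $b^*\psi_i$ and the divisor $b^*E+K_{W'/W}$, by change of variables.

By flattening and resolution, we may therefore assume that the MRC fibration is a holomorphic map $g:W\to Z$ with connected fibres onto a compact Kähler manifold $(Z,\omega_Z)$, and that
$$\text{every prime divisor }P\subset W\text{ with }\operatorname{codim}g(P)\ge2\text{ is }\mu\text{-exceptional}.\tag{3.1}$$
By Fubini's theorem,
$$|s_E|^2e^{-(1+\delta_i)\psi_i}\text{ is integrable on }W_z\text{ for all }i\text{ and almost every }z.\tag{3.2}$$
By (U), $K_Z$ has a weight $\varphi_Z$ with $dd^c\varphi_Z\ge0$. Put $d=\dim W-\dim Z$.

Call a line bundle $L$ on $W$ a *polarization* if:

* $c_1(L)+C\{g^*\omega_Z\}$ is Kähler for some $C$;
* $L$ is $g$-very ample;
* $L-D$ is $g$-generated for every component $D$ of $\Delta_W$.

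Polarizations are stable under positive multiples and under twisting by line bundles from $Z$.

Polarizations exist, by an argument of Claudon–Höring [ClH]. The general fibre of $g$ has no holomorphic forms of positive degree, so $H^{2,0}(W)=g^*H^{2,0}(Z)$. A rational class close to $\{\omega\}$ can therefore be written $\eta=\alpha+g^*\zeta$, with $\alpha$ Kähler and $\zeta$ of type $(2,0)+(0,2)$. Put $v=(d+1)g_*\eta^d\in\mathbb Q_{>0}$. Then
$$\eta-v^{-1}g^*g_*\eta^{d+1}=\alpha-v^{-1}g^*g_*\alpha^{d+1}.$$
This class is rational and of type $(1,1)$, and a large multiple of it is the class of a polarization.

Let $G$ be the reduced exceptional divisor of $\mu$. Let $\Sigma$ be the sum of the finitely many prime divisors $Q\subset Z$ for which $g^*Q$ is supported on $G$. Fix norms on the cohomology groups.

**Lemma 3.1.** *Let $(V,\Gamma)$ be $(W,G)$ or $(Z,\Sigma)$. There is a constant $C$ with the following property. For every $\xi\in H^{1,1}(V,\mathbb R)$, every $\mathbb R$-divisor $B$ supported on $\Gamma$, and every closed positive current $T\in\xi+\{B\}$,*
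$$T-[B]+C\|\xi\|\,[\Gamma]\ge0.$$

*Proof.* First consider $(W,G)$. We may pass to a higher model, since we can pull $T$ back and then push the inequality forward. By Hironaka's Chow lemma, we may then assume that there is an effective divisor $G'$ with support $G$ such that $-G'$ is $\mu$-ample. By compactness there is a constant $C_1$ with
$$|\xi\cdot\gamma|\le C_1\|\xi\|\,(-G'\cdot\gamma)$$
for all $\xi$ and all $\mu$-contracted curves $\gamma$.

Write $T=T'+[B']$, where $B'$ is supported on $G$ and $T'\ge0$ has zero generic Lelong number along each component of $G$. Put $B''=B-B'$, so that $T'\in\xi+\{B''\}$. Let $t$ be the least real number with $B''\le tG'$. Some component $P$ of $G$ does not occur in $tG'-B''$.

Choose $x\in P$, lying on no other component, with $\nu(T',x)=0$. Choose an irreducible $\mu$-contracted curve $\gamma$ through $x$. Demailly's regularization theorem gives $\{T'\}\cdot\gamma\ge0$. Hence
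$$0\le(\xi+\{B''\})\cdot\gamma\le\xi\cdot\gamma+t\,G'\cdot\gamma.$$
So $t\le C_1\|\xi\|$, which proves the claim for $(W,G)$.

For $(Z,\Sigma)$, apply this to $g^*T$. If a prime divisor $P$ dominates a component $Q$ of $\Sigma$ and has multiplicity $m$ in $g^*Q$, then $\nu(g^*T,P)=m\,\nu(T,Q)$. This gives the required lower bound on $\nu(T,Q)$. ∎

On either space, write $\xi\succeq0$ if $\xi+\{B\}$ is pseudo-effective for some $\mathbb R$-divisor $B$ supported on $\Gamma$. Write $\xi\approx0$ if $\xi=\{B\}$ for such a $B$. The lemma has three consequences.

* **(E1)** The condition $\xi\succeq0$ is closed, because it means that $\xi+C\|\xi\|\{\Gamma\}$ is pseudo-effective.
* **(E2)** A closed positive current in $\{B\}$, with $B$ supported on $\Gamma$, equals $[B]$. Indeed, the difference is positive and has class zero.
* **(E3)** If $\xi\succeq0$ and $-\xi\succeq0$, then $\xi\approx0$. Indeed, by (E2) the sum of the two positive currents is supported on $\Gamma$, so each of them is a divisor supported on $\Gamma$.

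## 4. Direct images

Put $k_i=\lceil(\varepsilon_i\delta_i)^{-1/2}\rceil$. Since $\varepsilon_i/\delta_i\to0$, we have
$$k_i\varepsilon_i\to0,\qquad k_i\delta_i\to\infty.\tag{4.1}$$
In this section $D$ denotes either $0$ or a prime component of $\Delta_W$.

For $r\ge1$, let $W^r$ be the component of the $r$-fold fibre product of $g$ that dominates $Z$. Let $\widetilde W\to W^r$ be a projective resolution that is an isomorphism over the regular values of $g$. For $r=1$ take $\widetilde W=W$.

Let $p_1,\dots,p_r:\widetilde W\to W$ and $\tilde g:\widetilde W\to Z$ be the projections. For a divisor or line bundle $M$ on $W$, put $\widetilde M=\sum_lp_l^*M$. We have
$$K_{\widetilde W/Z}=\sum_lp_l^*K_{W/Z}+R^+-R^-,$$
where $R^\pm$ are effective, have no common component, and lie over the critical values of $g$.

**Lemma 4.1.** *Let $L$ be a polarization and $B$ an effective integral divisor on $\widetilde W$. Let $\phi$ be a weight on $\widetilde L+B$ with $dd^c\phi\ge\tilde g^*\theta$. Put*
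$$M_i=\widetilde L-\widetilde D+B+k_i(\widetilde E+R^+).$$
*There are smooth closed forms $\theta_i\to\theta$ such that the following hold for large $i$.*

*(a) The class $c_1(M_i-rk_i\tilde g^*K_Z)-\tilde g^*\{\theta_i\}$ is pseudo-effective.*

*(b) $M_i$ has a weight $\beta_i$ with $dd^c\beta_i\ge\tilde g^*\theta_i$ such that, for almost every $z$, the function $|s\,s_{\widetilde E}^{k_i}|^2e^{-\beta_i}$ is bounded on $\widetilde W_z$ for every $s\in H^0(\widetilde W_z,\widetilde L-\widetilde D+B)$.*

*(c) Suppose that, for almost every $z$, every section of $M_i|_{\widetilde W_z}$ is divisible by $s_{\widetilde E}^{k_i}$. Then $\tilde g_*M_i$ has a metric of curvature $\ge\theta_i$.*

*Proof.* Choose a smooth weight $\phi_L$ on $L$ and $C>0$ with $dd^c\phi_L+Cg^*\omega_Z\ge C^{-1}\omega$. Put $t_i=Ck_i\varepsilon_i$, which tends to $0$. Define
$$\Phi_i=\sum_lp_l^*\big(k_i\psi_i-\log|s_D|^2+t_i\phi_L\big)+k_i\log|s_{R^-}|^2+(1-t_i)\phi+t_i\log|s_B|^2 .$$
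This is a weight on $M_i-rk_i\tilde g^*K_Z-k_iK_{\widetilde W/Z}$. For large $i$ we have $k_i\Delta_W\ge D$ and $t_i<1$, so
$$dd^c\Phi_i\ge\tilde g^*\theta_i,\qquad\theta_i:=(1-t_i)\theta-rCt_i\omega_Z.$$

Put $u=\phi+\log|s_B|^2$. By Skoda's theorem and Fubini's theorem, there is $c>0$ such that $e^{-cu}$ is integrable on almost every fibre. Locally on a general fibre,
$$e^{-\Phi_i/k_i}\le\mathrm{const}\cdot e^{-\sum_lp_l^*\psi_i}\cdot e^{-u/k_i}.$$
Consider the measure $|s_{\widetilde E}|^2dV$ on $\widetilde W_z=(W_z)^r$. By (3.2), the first exponential on the right is in $L^{1+\delta_i}$. The conjugate exponent is at most $2/\delta_i$, and the second exponential is in $L^{2/\delta_i}$ once $k_i\delta_i\ge2/c$.

By Hölder's inequality and (4.1), $|s_{\widetilde E}|^2e^{-\Phi_i/k_i}$ is therefore integrable on almost every fibre for large $i$. So the space $S_z$ of (P) contains
$$s_{\widetilde E}^{k_i}\cdot H^0(\widetilde W_z,\widetilde L-\widetilde D+B)\ne0.$$
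Now (P) gives (a). Twisting its conclusions by the weight $rk_i\varphi_Z$ gives (b) and (c). ∎

**Lemma 4.2.** *(a) We have $dd^c\varphi_Z=[N]$, where $N\ge0$ is an $\mathbb R$-divisor supported on $\Sigma$.*

*(b) For each polarization $L$ there is $j_0$ such that $H^0(W_z,L+jG)=H^0(W_z,L+j_0G)$ for all $j\ge j_0$ and almost every $z$.*

*Proof.* Apply Lemma 4.1 with $r=1$, $D=0$, $B=jG$, $\phi=\phi_L+\log|s_B|^2$ and $\theta=-C\omega_Z$. Note that $\theta$ does not depend on $j$.

Divide the class in Lemma 4.1(a) by $k_i$ and let $i\to\infty$. This shows that $E-g^*K_Z$ is pseudo-effective. By (E2), $g^*dd^c\varphi_Z\le[E]$. Hence $dd^c\varphi_Z$ vanishes on a dense Zariski open set. It is therefore a divisor, and its pull-back is supported on $G$. This proves (a).

For (b), apply Lemma 3.1 to the positive current
$$dd^c\beta_i-g^*\theta_i\in c_1(L)-g^*\{\theta_i\}+\{jG+k_iE\}.$$
We get an integer $j_0$, independent of $j$, such that this current dominates $[(j-j_0)G+k_iE]$ for large $i$. For $j\ge j_0$ this means that, locally,
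$$e^{\beta_i}\le\mathrm{const}\cdot|s_G^{j-j_0}s_E^{k_i}|^2.$$
By Lemma 4.1(b), every $s\in H^0(W_z,L+jG)$ is then divisible by $s_G^{j-j_0}$. ∎

For a line bundle $M$ on $W$, put $\mathcal V_j(M)=g_*\mathcal O_W(M+jG)$.

**Lemma 4.3.** *Let $L$ be a polarization, $j\ge0$ and $r=\operatorname{rk}\mathcal V_j(L)$. Then $r\,c_1(L)-g^*c_1(\mathcal V_j(L))\succeq0$.*

*Proof.* Write $\mathcal V=\mathcal V_j(L)$. Let $Z_1\subset Z$ be the open set over which $g$ is flat and $\mathcal V$ is locally free. Its complement has codimension at least two.

For a local frame $s_1,\dots,s_r$ of $\mathcal V$, the determinant $\det(p_l^*s_a)$ defines a nonzero section $\sigma$ of $\widetilde L+j\widetilde G-\tilde g^*\det\mathcal V$ over $Z_1$. By coherence of $\mathcal V$, the section $\sigma$ is meromorphic on $\widetilde W$. Its polar divisor $P$ lies over $Z\setminus Z_1$.

Let $\varphi_0$ be a smooth weight on $\det\mathcal V$. Apply Lemma 4.1(b) with
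$$D=0,\qquad B=j\widetilde G+P,\qquad\phi=\log|\sigma s_P|^2+\tilde g^*\varphi_0,\qquad\theta=dd^c\varphi_0 .$$
We obtain weights $\beta_i$ on $\widetilde L+j\widetilde G+k_i\widetilde E+P+k_iR^+$ with $dd^c\beta_i\ge\tilde g^*\theta_i$.

Let $R_1$ be the part of $R^+$ whose components meet $\tilde g^{-1}(Z_1)$. Over $Z_1$, the fibre product is a reduced, irreducible local complete intersection with relative dualizing sheaf $\bigotimes_lp_l^*K_{W/Z}$. Since the conductor is effective, $R_1$ is exceptional over the normalization of $W^r$.

The bundle $\widetilde L+j\widetilde G+k_i\widetilde E$ comes from $W^r$, and psh functions on a normal space extend across sets of codimension two. Hence $\beta_i'=\beta_i-k_i\log|s_{R_1}|^2$ is locally bounded above, and it still satisfies $dd^c\beta_i'\ge\tilde g^*\theta_i$.

The diagonal defines a meromorphic map $W\dashrightarrow\widetilde W$. The weight $\beta_i'$ is not identically $-\infty$ on its image. To see this, take $s=s_B\prod_lp_l^*s_0$ in Lemma 4.1(b), with $0\ne s_0\in H^0(W_z,L)$.

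Pull $dd^c\beta_i'$ back to a resolution of the diagonal map, and push it forward to $W$. The divisor $P+k_i(R^+-R_1)$ lies over $Z\setminus Z_1$, so by (3.1) it contributes a divisor supported on $G$. Thus $r\,c_1(L)-g^*\{\theta_i\}\succeq0$. Let $i\to\infty$ and use (E1). ∎

Let $\mathcal R(M)$ be the sheaf on $Z\setminus\Sigma$ whose sections over $U$ are the meromorphic sections of $M$ on $g^{-1}(U)$ that are holomorphic off $G$.

**Lemma 4.4.** *Let $L$ be a polarization and $M=L-D$. Then $\mathcal R(M)=\mathcal V_j(M)^{**}|_{Z\setminus\Sigma}$ for all large $j$.*

*Proof.* By Lemma 4.2(b), the sheaves $\mathcal V_j(L)$ with $j\ge j_0$ have the same rank $r$. Hence $\det\mathcal V_j(L)=\det\mathcal V_{j_0}(L)+Q_j$ for an increasing sequence of effective integral divisors $Q_j$.

Put $\xi=r\,c_1(L)-g^*c_1(\mathcal V_{j_0}(L))$. By Lemma 4.3, there are currents $T_j\ge[g^*Q_j]$ in classes $\xi+\{B_j\}$, with $B_j$ supported on $G$. By Lemma 3.1, the current $T_j-[B_j]+C\|\xi\|[G]$ is positive, and its class is independent of $j$. So the part of $g^*Q_j$ outside $G$ has bounded volume, and it must stabilize.

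By the definition of $\Sigma$, it follows that $Q_j$ stabilizes outside $\Sigma$. Hence so does $\mathcal V_j(L)^{**}$. The same holds for $\mathcal V_j(L-D)^{**}$, because $\mathcal V_j(L-D)$ consists of the sections of $\mathcal V_j(L)$ that vanish on $D$.

Since $\mathcal R(M)=\bigcup_j\mathcal V_j(M)$, we get $\mathcal R(M)\subset\mathcal V_j(M)^{**}$ for large $j$. Conversely, a section of $\mathcal V_j(M)^{**}$ is a meromorphic section of $M$ whose poles off $G$ lie over a fixed analytic subset of codimension at least two in $Z$. By (3.1) there are no such poles. ∎

For such $M$, the class $\lambda(M)=c_1(\mathcal V_j(M))/\operatorname{rk}\mathcal V_j(M)$ is therefore independent of $j\gg0$, up to $\approx$.

**Proposition 4.5.** *There is a polarization $L$ with the following property. Let $M$ be $mL$ with $m\ge1$, or $L-D$. Then $\lambda(M)\approx0$, and for every $\varepsilon>0$ the sheaf $\mathcal R(M)$ has a metric of curvature $\ge-\varepsilon\omega_Z$.*

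*Proof.* First let $L$ be any polarization. Lemma 4.3 says that
$$c_1(L)-g^*\lambda(L)\succeq0.\tag{4.2}$$

Suppose that $c_1(L)-g^*\{\theta\}\succeq0$. Then, for large $j$, the bundle $L+jG$ has a weight of curvature $\ge g^*\theta$. By Lemma 4.2(b), Lemma 4.1(c) applies with $r=1$ and $B=jG$. So the sheaves
$$\mathcal W_i(D)=g_*\mathcal O_W(L-D+jG+k_iE)$$
have metrics of curvature $\ge\theta_i$. By Lemma 4.4, their reflexive hulls equal $\mathcal R(L-D)$ outside $\Sigma$. Taking determinants and using (E1), we get
$$c_1(L)-g^*\{\theta\}\succeq0\quad\Longrightarrow\quad\lambda(L-D)-\{\theta\}\succeq0.\tag{4.3}$$

Let $H$ be a polarization. Combining (4.2) for $H$ with (4.3) for $mH$ gives $\lambda(mH)-m\lambda(H)\succeq0$. Combining (4.2) for $mH$ with (4.3) for $H$ gives the opposite inequality. By (E3), $\lambda(mH)\approx m\lambda(H)$.

Now put
$$L=\operatorname{rk}\mathcal V_j(H)\cdot H-g^*\det\mathcal V_j(H),\qquad j\gg0.$$
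Then $\lambda(mL)\approx0$ for all $m$. By (4.2), we may take $\theta=0$ in the second paragraph, for each $mL$. This gives the required metrics on $\mathcal R(mL)$ and $\mathcal R(L-D)$. It also gives $\lambda(L-D)\succeq0$.

Finally, the quotient $\mathcal W_i(0)/\mathcal W_i(D)$ modulo torsion inherits a metric of curvature $\ge\theta_i$, where $\theta_i\to0$. The first Chern class of the torsion is effective. Since $\lambda(L)\approx0$, (E1) gives $-\lambda(L-D)\succeq0$. By (E3), $\lambda(L-D)\approx0$. ∎

## 5. A flat connection in codimension one

We first contract $\Sigma$. The argument is the standard one for minimal models in numerical dimension zero; compare [Dru, MZ].

**Proposition 5.1.** *There is a bimeromorphic map $\tau:Z\dashrightarrow Y$ that extracts no divisor and contracts exactly the components of $\Sigma$. The variety $Y$ is Kähler with canonical singularities and $c_1(Y)=0$, and its reflexive sheaves of rank one are $\mathbb Q$-Cartier.*

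*Proof.* Choose a rational $a>0$ such that $(Z,a\Sigma)$ is klt. Choose $\varepsilon>0$ with $C\varepsilon\|\{\omega_Z\}\|<a$, where $C$ is the constant of Lemma 3.1. By Lemma 4.2(a), the class
$$\alpha=c_1(K_Z+a\Sigma)+\varepsilon\{\omega_Z\}=\{N+a\Sigma\}+\varepsilon\{\omega_Z\}$$
is big. Take $\tau,\rho,\rho',J$ as in (M).

Since $Y$ is normal, every positive current in $\rho'^*\alpha_Y+\{J\}$ dominates $[J]$. Apply this to $\rho^*([N+a\Sigma]+\varepsilon\omega_Z)$. We get $\rho_*J\le N+a\Sigma$, so only components of $\Sigma$ are contracted.

Conversely, take Kähler forms $\hat\omega_n$ on $\hat Z$ whose classes tend to $\rho'^*\alpha_Y$. The currents $\rho_*(\hat\omega_n+[J])$ have divisorial part $\rho_*J$, and their classes tend to $\alpha$. Lemma 3.1 gives
$$\rho_*J\ge N+\big(a-C\varepsilon\|\{\omega_Z\}\|\big)\Sigma.$$
So every component of $\Sigma$ is contracted.

The weight $\varphi_Z$ is pluriharmonic off $\Sigma$. It gives a pluriharmonic weight on $K_Y$ outside a set of codimension two, and this extends by normality. Thus $c_1(Y)=0$.

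The discrepancy divisor of $\rho'$ is therefore numerically equivalent to $K_{\hat Z}$, so it is pseudo-effective. It is effective by (E2), whose proof applies to any Kähler resolution of a normal variety. So $Y$ has canonical singularities. ∎

Choose Zariski open sets $Z^*\subset Z\setminus\Sigma$ and $Y^*\subset Y_{\rm reg}$ that are identified by $\tau$, with complements of codimension at least two in $Z\setminus\Sigma$ and in $Y$. Identify $g^{-1}(Z^*)\setminus\operatorname{Exc}(\mu)$ with its image $X^*\subset X$. By (3.1) and the definition of $\Sigma$, the set $X\setminus X^*$ has codimension at least two. Let $h:X^*\to Y^*$ be the induced map.

**Proposition 5.2.** *The map $h$ is a submersion. There is a holomorphic splitting $T_{X^*}=\ker dh\oplus\mathcal G$, where $\mathcal G$ is integrable and tangent to every component of $\Delta$.*

*Proof.* Take $L$ and $M$ as in Proposition 4.5. For $j\gg0$, the reflexive sheaf
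$$\mathcal F(M)=(\rho'_*\rho^*\mathcal V_j(M))^{**}$$
on $Y$ equals $\mathcal R(M)$ on $Y^*$. Since $\lambda(M)\approx0$, its determinant has a pluriharmonic weight on $Y^*$. Hence $c_1(\mathcal F(M))=0$.

The class of $\rho'^*\omega_Y$ is big. So there are $C'>0$ and a quasi-psh function $u$ on $\hat Z$ with $C'\rho'^*\omega_Y+dd^cu\ge\rho^*\omega_Z$. Multiplying a metric of curvature $\ge-\varepsilon\omega_Z$ by $e^{-\varepsilon u}$ gives a metric of curvature $\ge-C'\varepsilon\omega_Y$. Hence $\mathcal F(M)$ is pseudo-effective.

Apply (F), and then apply Lemma 2.1 on a Galois-equivariant Kähler resolution of $Y'$. The canonical connections are Galois-invariant, and $Y'\to Y$ is étale over $Y^*$. So the sheaves $\mathcal R(M)$ are vector bundles on $Y^*$ with flat holomorphic connections. The maps
$$\operatorname{Sym}^m\mathcal R(L)\to\mathcal R(mL),\qquad\mathcal R(L-D)\to\mathcal R(L)$$
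extend to $Y'$ by reflexivity, so they are parallel.

Let $U\subset Y^*$ be a ball, and let $e_0,\dots,e_n$ be a parallel frame of $\mathcal R(L)$ on $U$. The $e_a$ are holomorphic sections of $L$ on $\Omega=h^{-1}(U)$. Since $g_*L\subset\mathcal R(L)$ and $L$ is $g$-very ample, the map
$$\iota=(h,[e_0:\dots:e_n]):\Omega\to U\times\mathbb P^n$$
is a holomorphic immersion.

Fix a very general $z\in U$. Let $F_0\subset\mathbb P^n$ be the Zariski closure of $[e](h^{-1}(z))$. It has dimension $d$, because $[e]$ is a rational map on the projective manifold $W_z$.

Let $p$ be a homogeneous polynomial of degree $m$ that vanishes on $F_0$. Then $p(e)$ is a parallel section of $\mathcal R(mL)$. It vanishes at $z$ by base change, so it vanishes identically. Thus
$$\iota(\Omega)\subset U\times F_0.$$

Both sides have dimension $\dim U+d$. Hence the subbundle $d\iota(T_\Omega)$ contains $T_U\oplus0$ on a dense open set, and by continuity it does so everywhere. Let $\mathcal G$ be the preimage of $T_U\oplus0$ under $d\iota$. It is integrable and maps isomorphically onto $h^*T_U$. Two parallel frames differ by a constant matrix, so these distributions glue over $Y^*$.

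Finally, let $D$ be a component of $\Delta_W$. The sheaf $\mathcal R(L-D)$ is spanned by constant combinations of the $e_a$. Their common zero set in $\Omega$ is $D\cap\Omega$, because $L-D$ is $g$-generated. Since $[e]$ is constant along the leaves of $\mathcal G$, the distribution $\mathcal G$ is tangent to $D$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** The map $f\circ\mu$ contracts the rationally connected general fibres of $g$. It therefore induces a holomorphic map $f_Z:Z\to A$, and $f=f_Z\circ h$ on $X^*$.

Take the cover $T\times Y_1\to Y$ from (T). A resolution of $Y_1$ has irregularity zero. So the induced meromorphic map $T\times Y_1\dashrightarrow A$ is, up to translation, a homomorphism $T\to A$ composed with the projection. This homomorphism is surjective by the assumption on $f(X)$.

The coordinate vector fields $\partial_1,\dots,\partial_q$ of $A$ therefore lift to $T\times Y_1$. Averaging over the sheets of the cover gives lifts $v_1,\dots,v_q$ on $Y_{\rm reg}$, and these extend to $Y$. They commute, because $Y$ is not uniruled and so $\operatorname{Aut}^0(Y)$ is a compact torus [Fuj].

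Lift the $v_k$ to sections of $\mathcal G$ on $X^*$. The lifts commute, because $\mathcal G$ is integrable. They extend to holomorphic vector fields on $X$, because $X$ is normal and $X\setminus X^*$ has codimension at least two.

Since $X$ is compact, these vector fields integrate to an action of $\mathbb C^q$. The action preserves the components of $\Delta$ and satisfies $f(t\cdot x)=f(x)+t$. In particular $f$ is surjective. Put $F=f^{-1}(0)$. The map
$$\mathbb C^q\times F\to X\times_A\mathbb C^q,\qquad(t,x)\mapsto(t\cdot x,t)$$
is an isomorphism, with inverse $(x,t)\mapsto(t,(-t)\cdot x)$. It exhibits $(X,\Delta)$ as the bundle associated with the action of $\Lambda$ on $(F,\Delta_F)$. ∎

**Proof of Theorem 3.** We follow an argument of Höring [Hör]. By Hartogs' theorem, the splitting of Proposition 5.2 extends to a splitting $T_X=\mathcal H\oplus\mathcal G$ into integrable subbundles.

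For general $z$, the set $\mu(W_z)$ is irreducible of dimension $d$ and generically tangent to $\mathcal H$. It is therefore a compact leaf of $\mathcal H$, bimeromorphic to $W_z$. These leaves are dense in $X$. Their volumes, for a fixed Hermitian metric, are bounded by a constant multiple of $\int_{W_z}\omega^d$, which does not depend on $z$.

The volume of leaves is lower semicontinuous. So all leaves have uniformly bounded volume and are compact. By [Eps], their holonomy groups are finite.

Let $\ell$ be a leaf with holonomy group of order $m$. By Reeb stability, its holonomy cover is a deformation of a general leaf $\mu(W_z)$. Hence
$$m\,\chi(\mathcal O_\ell)=\chi(\mathcal O_{W_z})=1,$$
so $m=1$. The leaf space is therefore a compact manifold $S$, bimeromorphic to $Z$, and $\pi:X\to S$ is a submersion. The integrable complement $\mathcal G$ is tangent to $\Delta$, so $\pi$ is locally constant by Ehresmann's theorem.

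On $X^*$ we have $\pi^*K_S=\det\mathcal G^*=h^*K_{Y^*}$, and this bundle has a pluriharmonic weight. The weight extends to $X$. Its local expressions are constant on the fibres of $\pi$, so it descends to $S$. Hence $c_1(S)=0$.

If $\omega_X$ is a Kähler form on $X$, then $\pi_*\omega_X^{d+1}$ is a Kähler form on $S$. The fibre of $\pi$ is rationally connected, hence simply connected. The Beauville–Bogomolov decomposition of $S$ gives the last assertion. ∎

## 7. The Moishezon case without (U), (M) and (F)

Suppose that $X$ is Moishezon, and that each non-integrability locus in (K) misses a nonempty fibre of $f\circ\mu$. This includes the projective and Moishezon cases of Theorem 1.

Let $X\to Y\to A$ be the Stein factorization of $f$. In place of the MRC fibration, take a model $g:W\to Z$ of $X\to Y$ that satisfies (3.1), with $W$ and $Z$ projective manifolds. Then (3.2) holds and polarizations exist. Also $K_Z$ has a nonzero section, because $Z$ is generically finite over a subvariety of a torus. Lemma 3.1 and Section 4 use nothing else about $g$.

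By Lemma 4.2(a), every pluricanonical divisor on $Z$ is supported on $\Sigma$, so $\kappa(Z)=0$. By Kawamata's theorem [Kaw], $Y$ is an abelian variety, étale over $A$.

The exceptional divisor of $Z\to Y$ is then the support of the canonical divisor, so it lies in $\Sigma$. It equals $\Sigma$, because every prime divisor of $Y$ is dominated by a divisor of $X$. Thus Proposition 5.1 holds for this $Y$.

On a projective manifold, (F) holds without a cover by [HIM]. The proofs of Proposition 5.2 and Theorem 2 now apply unchanged.

## References

* [BCDG] I. Biswas, J. Cao, S. Dumitrescu, H. Guenancia, *Geometry of K-trivial Moishezon manifolds: decomposition theorem and holomorphic geometric structures*, arXiv:2306.16729.
* [Bou] S. Boucksom, *Divisorial Zariski decompositions on compact complex manifolds*, Ann. Sci. ENS 37 (2004).
* [BP] B. Berndtsson, M. Păun, *Bergman kernels and the pseudoeffectivity of relative canonical bundles*, Duke Math. J. 145 (2008); *Bergman kernels and subadjunction*, arXiv:1002.4145.
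* [Cao17] J. Cao, *Ohsawa–Takegoshi extension theorem for compact Kähler manifolds and applications*, Springer INdAM Ser. 21 (2017).
* [Cao19] J. Cao, *Albanese maps of projective manifolds with nef anticanonical bundles*, Ann. Sci. ENS 52 (2019).
* [CCM] F. Campana, J. Cao, S. Matsumura, *Projective klt pairs with nef anti-canonical divisor*, Algebr. Geom. 8 (2021).
* [CDM] J. Cao, Y. Deng, S. Matsumura, *A flatness criterion for pseudo-effective sheaves on compact Kähler spaces*, arXiv:2609.05154.
* [CGGN] B. Claudon, P. Graf, H. Guenancia, P. Naumann, *Kähler spaces with zero first Chern class: Bochner principle, Albanese map and fundamental groups*, J. reine angew. Math. 786 (2022).
* [CH] J. Cao, A. Höring, *A decomposition theorem for projective manifolds with nef anticanonical bundle*, J. Algebraic Geom. 28 (2019).
* [ClH] B. Claudon, A. Höring, *Projectivity criteria for Kähler morphisms*, preprint (2024).
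* [Deng] Y. Deng, *A note on the Simpson correspondence for semistable Higgs bundles*, Pure Appl. Math. Q. 17 (2021).
* [DPS94] J.-P. Demailly, T. Peternell, M. Schneider, *Compact complex manifolds with numerically effective tangent bundles*, J. Algebraic Geom. 3 (1994).
* [DPS01] J.-P. Demailly, T. Peternell, M. Schneider, *Pseudo-effective line bundles on compact Kähler manifolds*, Internat. J. Math. 12 (2001).
* [Dru] S. Druel, *Quelques remarques sur la décomposition de Zariski divisorielle sur les variétés dont la première classe de Chern est nulle*, Math. Z. 267 (2011).
* [EIM] S. Ejiri, M. Iwai, S. Matsumura, *On asymptotic base loci of relative anti-canonical divisors of algebraic fiber spaces*, J. Algebraic Geom. 32 (2023).
* [Eps] D. B. A. Epstein, *Foliations with all leaves compact*, Ann. Inst. Fourier 26 (1976).
* [FGSW] X. Fu, B. Guo, J. Song, J. Wang, *Fundamental groups of compact Kähler varieties with nef anticanonical bundle*, arXiv:2602.07420.
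* [Fuj] A. Fujiki, *On automorphism groups of compact Kähler manifolds*, Invent. Math. 44 (1978).
* [HIM] G. Hosono, M. Iwai, S. Matsumura, *On projective manifolds with pseudo-effective tangent bundle*, J. Inst. Math. Jussieu 21 (2022).
* [HLX] C. Hacon, Y. Li, L. Xie, *Fujiki class $\mathcal C$ varieties and a Kähler criterion*, arXiv:2608.20588.
* [Hör] A. Höring, *Uniruled varieties with split tangent bundle*, Math. Z. 256 (2007).
* [HPS] C. Hacon, M. Popa, C. Schnell, *Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and Păun*, Contemp. Math. 712 (2018).
* [HX] C. Hacon, L. Xie, *On the Kähler MMP and the transcendental base-point-free theorem*, arXiv:2607.24986.
* [Kaw] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).
* [MW] S. Matsumura, J. Wang, *Structure theorem for projective klt pairs with nef anti-canonical divisor*, arXiv:2105.14308.
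* [MWWZ] S. Matsumura, J. Wang, X. Wu, Q. Zhang, *Beauville–Bogomolov–Yau decomposition for Kähler generalized pairs*, arXiv:2506.23218.
* [MZ] S. Matsumura, G. Zhong, *Positivity of compact Kähler varieties admitting an int-amplified endomorphism*, arXiv:2609.09869.
* [Ou] W. Ou, *A characterization of uniruled compact Kähler manifolds*, arXiv:2501.18088.
* [PT] M. Păun, S. Takayama, *Positivity of twisted relative pluricanonical bundles and their direct images*, J. Algebraic Geom. 27 (2018).
* [Sim] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).
* [Zha] Q. Zhang, *On projective varieties with nef anticanonical divisors*, Math. Ann. 332 (2005).
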